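\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sk}{Sk}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{quest}[subsection]{Question}

\begin{document}
\title[Wronskians and dual complexes]{Wronskians, log terminal singularities, and dual complexes in any characteristic}
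\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the dual complex of a klt singularity is contractible, in every dimension and characteristic. We also show that the dual complex of a semistable Calabi--Yau degeneration collapses onto the essential skeleton, in every residue characteristic. In place of the minimal model program, the proofs use a division theorem for adjoint linear series, obtained from Wronskians.
\end{abstract}

A simple normal crossing (SNC) divisor $\Delta$ determines a cell complex $\cD(\Delta)$, its dual complex, with a $q$-simplex for each component of an intersection of $q+1$ of its components. When $\Delta$ is the exceptional divisor of a resolution of an isolated singularity, the homotopy type of $\cD(\Delta)$ depends only on the singularity. This is due to Stepanov \cite{step} in characteristic zero and to Thuillier \cite{th} over any perfect field. Stepanov asked whether the complex is contractible for rational singularities. It need not be \cite{payne}, but de Fernex, Koll\'ar and Xu \cite{dfkx} proved that it is contractible for complex Kawamata log terminal (klt) singularities. Building on their work, Nicaise and Xu \cite{nx} proved that the dual complex of a degeneration of Calabi--Yau varieties in characteristic zero retracts onto the essential skeleton of Kontsevich and Soibelman \cite{ks,mn}. Burke \cite{burke} has recently refined and extended the results of \cite{dfkx} over $\mathbb C$.

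All of these retractions are built from the steps of a minimal model program. This leaves the following question.

\begin{quest}
Is the dual complex of a klt singularity contractible in characteristic $p$? Does the dual complex of a Calabi--Yau degeneration retract onto the essential skeleton when the residue field has characteristic $p$?
\end{quest}

The argument of \cite{dfkx} can be adapted where the program is available. This was done for threefolds by Nakamura \cite{nak} and by Hacon and Witaszek \cite{hw5}, and parts of the program are known for fourfolds \cite{hw4}. For degenerations of curves, see \cite{bn}. In higher dimensions the program is open, and as far as we know so was the question. We answer it without restrictions on the dimension or on $p$. The following summarizes theorems \ref{sing} and \ref{cy}, where the precise hypotheses can be found.

\begin{thm}\label{intro}
\begin{enumerate}
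\item[]
\item Let $x$ be a closed point of a klt pair of dimension at least two over a perfect field. Take a log resolution which dominates the blow-up of $x$ and has a relatively ample exceptional divisor. Then the dual complex of the fibre over $x$ is collapsible, and in particular contractible.
\item Let $X$ be a smooth projective variety with torsion canonical class, over a discretely valued field with perfect residue field. Then the dual complex of any projective semistable model of $X$ collapses onto the essential skeleton. For families over a curve, the same holds for any projective SNC model.
\end{enumerate}
\end{thm}

In particular, the essential skeleton of a $p$-adic Calabi--Yau variety with a projective semistable model is a strong deformation retract of the Berkovich space. We also treat log canonical singularities, degenerations with pseudoeffective canonical class, and Fano degenerations over a curve. The resolution or model is always part of the data, and we prove nothing about its existence.

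Let us explain the method. Rather than modify the ambient scheme, we move a divisor class $K+\Delta+tA$, with $A$ ample and $t$ decreasing, and discard each stratum when it enters the non-nef locus. The strata discarded at the same moment determine a linear form $\gamma$ on divisors, which plays the role of an extremal ray. If $\gamma(E)>0$ for a component $E$ of $\Delta$, these strata come in pairs which differ by intersecting with $E$, and each pair is an elementary collapse. This pairing is the one in \cite[thm 19]{dfkx}, where it is deduced from the Koll\'ar--Shokurov connectedness theorem on an actual contraction. We deduce it from a division theorem, which rests on the fact that a Wronskian adds copies of $K+\Delta$ to the degree of a family of sections without lowering their orders of vanishing along strata. Neither vanishing theorems nor finite generation are needed, so the proof is also different in characteristic zero.

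Several ingredients are borrowed. Wronskians in arbitrary characteristic are classical, see \cite{sv}. The way we combine valuations into a filtration is a form of the geodesics between filtrations used in K-stability \cite{blxz}. We pass from a filtration to a valuation by Berkovich's argument that a Banach ring has nonempty spectrum \cite[1.2.1]{berk90}. Measuring a valuation by its effect on top forms follows Temkin \cite{temkin}.

In the first section we construct the Wronskians, and in the second we prove the division theorem. Section 3 contains the pairing and the resulting collapsing theorem. We apply it to singularities in section 4, and to degenerations in section 5. An elementary collapse removes a cell $\sigma$ and a facet of $\sigma$ which is a proper face of no other cell. A complex is collapsible if a sequence of these reduces it to a point.

\section{Properties of Wronskians}

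Throughout, $Y$ is a regular integral scheme, projective over a local ring $R$. We are given an SNC divisor $\Gamma=E_1+\dots+E_r$ on $Y$, such that the reduced closed fibre of $Y\to\Spec R$ is $\Delta=E_1+\dots+E_s$ for some $1\le s\le r$. We assume that we are in one of two cases.
\begin{enumerate}
\item[(a)] $R$ is the local ring at a closed point of a variety over a perfect field $k$, and $K$ is a canonical divisor of $Y$ over $k$. We also allow a $\Q$-divisor $B=\sum b_lB_l$, with $0\le b_l\le1$ and $\Gamma+\sum B_l$ reduced and SNC.
\item[(b)] $R$ is a discrete valuation ring with perfect residue field and uniformizer $\varpi$, and $Y$ is flat over $R$ with closed fibre $\sum m_iE_i$, where every $m_i$ is invertible in $R$. Here $\Gamma=\Delta$, $B=0$, and $K$ is a relative canonical divisor.
\end{enumerate}
Put $\kappa=K+\Gamma+B$. A \emph{stratum} is a component $Z$ of $\bigcap_{i\in I}E_i$, where $I=I(Z)\subseteq\{1,\dots,s\}$. We count $Y$ as a stratum, with $I(Y)=\emptyset$. The other strata are projective over the residue field, and they index the cells of $\cD(\Delta)$.

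Let $Z\ne Y$ be a stratum, $z_i$ local equations of the $E_i$, and $w\in\Z_{>0}^{I(Z)}$. Near $Z$, let $\fa_e$ be the ideal generated by the monomials $z^\alpha$ with $w\cdot\alpha\ge e$. The \emph{monomial valuation} $v_w$ assigns to a section of a line bundle the largest $e$ such that the section lies in $\fa_e$ at the generic point of $Z$. Since $\fa_e$ is primary, it then lies in $\fa_e$ at every point of $Z$. For $w=(1,\dots,1)$ we get the multiplicity $\mult_Z$. We also count the trivial valuation $\mult_Y$ as monomial. Valuations extend linearly to $\Q$-divisors.

Let $\Lambda$ be the free abelian group on the $E_i$, the $B_l$, $K$, and finitely many further divisors, one of which is ample. Set
$$\tilde Y=\Spec_Y\bigoplus_{D\in\Lambda}\OO_Y(D),\qquad \cR=H^0(\tilde Y,\OO)=\bigoplus_{D\in\Lambda}\cR_D,\qquad \cR_D=H^0(Y,\OO(D)).$$
Thus $\tilde Y$ is a torsor over $Y$ under the torus with character group $\Lambda$. Let $s_i\in\cR_{E_i}$ and $s'_l\in\cR_{B_l}$ be the canonical sections.

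\begin{lemma}\label{smooth}
There is an equivariant morphism $q:\tilde Y\to T$ to an affine scheme, which is a localization of a smooth morphism of relative dimension $d\geq1$, with the following properties. The $s_i$ are pulled back from $T$. The relative differentials $ds'_l$ are everywhere linearly independent. The sheaf $\omega_{\tilde Y/T}$ is generated by a homogeneous element $\Omega$ of degree $-K-\Gamma$.
\end{lemma}

\begin{proof}
Locally $\tilde Y$ is the product of $Y$ with a torus, and $s_i=z_i\lambda_i$, where the $\lambda_i$ are among the coordinates of the torus. The $s_l'$ have the same form. The canonical sheaf of $\tilde Y$, over $k$ or $R$ respectively, is the pullback of $\OO(K)$, so it has a generator of degree $-K$.

In case (a), take $q=(s_1,\dots,s_r):\tilde Y\to T=\mathbb A^r_k$. The SNC condition makes all the $ds_i$ and $ds'_l$ linearly independent at each point. The generator $dt_1\wedge\dots\wedge dt_r$ of $\omega_T$ has degree $\Gamma$, and the lemma follows.

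In case (b), the function $\tau=1/\varpi$ is a unit of $\cR$ of degree $\sum m_iE_i$. The $s_i$ and $\tau$ define a morphism to
$$T=\Spec R[t_1,\dots,t_r,\tau^{\pm1}]\big/\big(\textstyle\prod t_i^{m_i}-\varpi\tau\big).$$
Every point of $Y$ specializes to the closed fibre, so we check smoothness near a point of it. Suppose that this point lies on $E_i$ exactly for $i\in I$. After extracting a root of a unit, which is \'etale, $Y$ is smooth over $U=\Spec R[z_i: i\in I]/(\prod_Iz_i^{m_i}-\varpi)$. Then $q$ factors through a smooth map to $U\times\G_m^r$, followed by
$$t_i=z_i\lambda_i\ \ (i\in I),\qquad t_i=\lambda_i\ \ (i\notin I),\qquad\tau=\textstyle\prod\lambda_i^{m_i}.$$
Let $T'\subset T$ be the open set where $t_i\neq0$ for $i\notin I$. These formulas identify $U\times\G_m^r$ with the hypersurface $\prod_I\lambda_i^{m_i}=\tau/\prod_{i\notin I}t_i^{m_i}$ in $T'\times\G_m^I$. It is smooth over $T'$ because the $m_i$ are invertible. Finally, $\omega_{T/R}$ is generated by the residue of $dt_1\wedge\dots\wedge dt_r\wedge d\tau/(\prod t_i^{m_i}-\varpi\tau)$, which has degree $\Gamma$.
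\end{proof}

The sheaf of principal parts of order $n$ of $\tilde Y/T$ is locally free of rank $p_n=\binom{d+n}{d}$. It is filtered with quotients $\mathrm{Sym}^e\Omega^1_{\tilde Y/T}$ for $e\le n$. Its determinant is therefore $\omega_{\tilde Y/T}^{\mu_n}$, where
$$\mu_n=\frac{np_n}{d+1}$$
is the sum of the exponents of any one variable over all monomials of degree $n$ in $d+1$ variables. Writing $j^n$ for the $n$-jet, we define the \emph{Wronskian} of $p_n$ functions on $\tilde Y$ by
$$W_n(f_1,\dots,f_{p_n})=\frac{j^nf_1\wedge\dots\wedge j^nf_{p_n}}{\Omega^{\mu_n}}.$$
We abbreviate $W_1(f_0,\dots,f_d)$ to $[f_0,\dots,f_d]$. Note that $[1,h_1,\dots,h_d]=\pm dh_1\wedge\dots\wedge dh_d/\Omega$.

\begin{lemma}
The following hold for homogeneous elements of $\cR$.
\begin{enumerate}
\item[(W1)] $W_n$ is $\OO(T)$-multilinear, and $W_n(f_1,\dots,f_{p_n})$ is homogeneous of degree $\sum\deg f_i+\mu_n(K+\Gamma)$.
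\item[(W2)] $W_n(gf_1,\dots,gf_{p_n})=g^{p_n}W_n(f_1,\dots,f_{p_n})$.
\item[(W3)] The Wronskian $W_n$ of the monomials of degree $n$ in $f_0,\dots,f_d$ is $\pm[f_0,\dots,f_d]^{\mu_n}$.
\item[(W4)] $v(W_n(f_1,\dots,f_{p_n}))\ge\sum v(f_i)$ for every monomial valuation $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(W1) follows from the construction, which is equivariant. Multiplication by $j^ng$ preserves the filtration and acts as $g$ on the quotients, which gives (W2).

By (W2) and $np_n=(d+1)\mu_n$, it suffices to prove (W3) for local sections $1,h_1,\dots,h_d$. Write $j^nh_i=h_i+\delta_i$, where $\delta_i$ lifts $dh_i$. The jets of the monomials $h^\alpha$, $|\alpha|\le n$, are related to the $\delta^\alpha$ by a unitriangular matrix. The exterior product of the $\delta^\alpha$ can be computed on the graded quotients, and equals $\pm(dh_1\wedge\dots\wedge dh_d)^{\mu_n}$.

For (W4), the pullback of $\fa_e$ to $\tilde Y$ is generated by monomials in the $s_i$. These lie in $\OO(T)$, and $W_n$ is $\OO(T)$-multilinear on local sections.
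\end{proof}

\section{A division theorem}

Fix a rational subspace $V\subseteq\Lambda\otimes\R$ containing $\kappa$, the $E_i$ and an ample divisor. Let $\cA\subset V$ be the open convex cone generated by the ample divisors in $V$. We call the elements of $\kappa+\cA$ \emph{adjoint}. Choose a norm on $V$ with $\|E_i\|\le1$, and give $V^*$ the dual norm. Choose also $H\in\Lambda\cap\cA$ so ample that $\|H\|\ge1$, that $\bigoplus_{n\ge0}\cR_{nH}$ is generated over $\cR_0$ by $\cR_H$, that $\mathcal I_Z(H)$ is globally generated for every stratum $Z$, and that some $a\in\cR_H$ vanishes identically on no stratum.

Let $N$ be a positive rational combination of monomial valuations. A \emph{test} for $N$ consists of a point $y\in Y$, a semivaluation $\xi:\OO_{Y,y}\to[0,\infty]$ and a linear form $\beta\in V^*$, such that
\begin{equation}\label{test}
\beta(\kappa)\ge0,\qquad\text{and}\qquad \xi(f)+\beta(D)\ge N(f)\quad\text{for all }D\in\Lambda\cap V,\ f\in\cR_D.
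\end{equation}
Here $\xi$ is evaluated on sections and divisors by trivializing at $y$.

\begin{thm}\label{division}
Let $G$ be an effective $\Q$-divisor with $G\sim_\Q D$, where $D\in V$ is rational. Suppose that $\lambda\in\R$ satisfies $\xi(G)+\beta(D)\ge\lambda$ for every test for $N$. Then for any monomial valuation $v$ and rational $\epsilon>0$, there is an effective $G'\sim_\Q D+\epsilon H$ with
$$N(G')\ge\lambda-\epsilon,\qquad v(G')\le v(G).$$
\end{thm}

We first prove three lemmas. Call a function $u$ from the homogeneous elements of $\cR$ to $[0,\infty]$ \emph{admissible} if $u(0)=\infty$ and
\begin{gather*}
u(f+f')\ge\min(u(f),u(f'))\quad\text{when }\deg f=\deg f',\\
u(ff')\ge u(f)+u(f'),\qquad u(f^n)=nu(f)\quad(n\geq1),\\
u([f_0,\dots,f_d])\ge u(f_0)+\dots+u(f_d).
\end{gather*}
For $f\in\cR_D$, put
$$F(f)=\sup\Big\{\min_eN(f_e)\ :\ f=\sum_ef_e,\ f_e\in\cR_D\Big\},\qquad\rho(f)=\lim_{n\to\infty}\frac{F(f^n)}n,$$
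where the sums are finite and $N(0)=\infty$.

\begin{lemma}
The limit exists in $[0,\infty]$, and $\rho$ is admissible with $\rho\ge F\ge N$.
\end{lemma}

\begin{proof}
We have $F(f+f')\ge\min(F(f),F(f'))$. Since $N(ff')=N(f)+N(f')$, we have $F(ff')\ge F(f)+F(f')$. So the limit exists and equals $\sup F(f^n)/n$. It follows that $\rho\ge F\geq N$, that $\rho(f^n)=n\rho(f)$, and that $\rho(ff')\ge\rho(f)+\rho(f')$.

Given finitely many $f_i$ and real numbers $\rho_i<\rho(f_i)$, there is a constant $C$ such that
$$F\Big(\prod f_i^{\alpha_i}\Big)\ge\sum\alpha_i\rho_i-C$$
for all exponents $\alpha$. With the binomial formula, this gives the inequality for sums. By (W1) and (W4), the value of $F$ on a Wronskian is at least the sum of its values on the entries. So (W3) gives
$$F\big([f_0,\dots,f_d]^{\mu_n}\big)\ge\mu_n\sum\rho_i-p_nC.$$
Divide by $\mu_n$ and let $n\to\infty$. As $p_n/\mu_n\to0$, we obtain $\rho([f_0,\dots,f_d])\ge\sum\rho_i$.
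\end{proof}

\begin{lemma}\label{zorn}
If $\rho(g)<\infty$, there is an admissible $u\ge\rho$ with $u(1)=0$, $u(g)=\rho(g)$, and $u(ff')=u(f)+u(f')$ for all homogeneous $f,f'$.
\end{lemma}

\begin{proof}
For admissible $u$ and $u(h)<\infty$, consider the nondecreasing limit
$$u_h(f)=\lim_{n\to\infty}\big(u(fh^n)-nu(h)\big).$$
Then $u_h\ge u$, $u_h(1)=0$ and $u_h(hf)=u(h)+u_h(f)$. Moreover $u_h$ is admissible. The last condition follows from the identity $[h^nf_0,\dots,h^nf_d]=h^{n(d+1)}[f_0,\dots,f_d]$ of (W2), and the others are immediate.

Consider the admissible $u\ge\rho$ with $u(1)=0$ and $u(gf)=\rho(g)+u(f)$ for all $f$. This set contains $\rho_g$, and is closed under suprema of chains and under $u\mapsto u_h$. By Zorn's lemma it has a maximal element $u$. If $u(h)<\infty$ then $u_h=u$, so $u(hf)=u(h)+u(f)$. If $u(h)=\infty$, both sides are infinite.
\end{proof}

\begin{lemma}\label{decomp}
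If $u$ is as in lemma \ref{zorn} and $u(a)<\infty$, then there is a test for $N$ such that $u(f)=\xi(f)+\beta(D)$ for all $D\in\Lambda\cap V$ and $f\in\cR_D$.
\end{lemma}

\begin{proof}
As $\cR_H$ is a finite $\cR_0$-module and $u\ge0$, the minimum of $u$ on $\cR_H$ is attained at some $a_0$, and it is finite. The formula $\xi(f/a_0^n)=u(f)-nu(a_0)$, for $f\in\cR_{nH}$, defines a semivaluation on the ring of the affine open set $\{a_0\ne0\}\subseteq Y$. It is nonnegative by the choice of $H$. Let $y$ be the prime ideal $\{\xi>0\}$. Then $\xi$ extends to $\OO_{Y,y}$.

Given $D\in\Lambda$, choose $n\gg0$ and sections $e^\pm\in\cR_{nH\pm D}$ which do not vanish at $y$. Then $u(e^+)+u(e^-)=2nu(a_0)$ is finite. For $f\in\cR_D$ we have
$$\xi(f)=\xi(fe^-/a_0^n)=u(f)+u(e^-)-nu(a_0).$$
So $u(f)=\xi(f)+\beta(D)$ with $\beta(D)=nu(a_0)-u(e^-)$. This number does not depend on the choices, and is additive in $D$. Extend $\beta$ linearly. The second condition in \eqref{test} holds because $u\ge N$.

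It remains to bound $\beta(\kappa)$. The open set $\{a_0\neq0\}\subset\tilde Y$ is affine with ring $\cR[1/a_0]$. Hence, at a point over $y$, we can complete the $ds'_l$ to a basis $dh_1,\dots,dh_d$ of $\Omega^1_{\tilde Y/T}$ with all $h_i\in\cR$ homogeneous. The section $[1,h_1,\dots,h_d]$ then does not vanish at $y$, so
$$\beta(K+\Gamma)+\sum\beta(\deg h_i)=u([1,h_1,\dots,h_d])\ge\sum u(h_i)\ge\sum_l\xi(B_l)+\sum\beta(\deg h_i).$$
Thus $\beta(K+\Gamma)\ge\xi(B)$, and $\beta(\kappa)\ge\xi(B)+\beta(B)=\sum b_lu(s'_l)\ge0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{division}]
Choose $m>0$ with $m\epsilon\in\Z$ and $mG=\dv(g_1)$ for some $g_1\in\cR_{mD}$. Put $g=g_1a^{m\epsilon}$. We claim that $\rho(g)\ge m\lambda$. We may assume that $\rho(g)$ is finite, and take $u$ as in lemma \ref{zorn}. Then $u(a)$ is finite, so lemma \ref{decomp} gives a test, and
$$\rho(g)=u(g)\ge u(g_1)=m(\xi(G)+\beta(D))\ge m\lambda.$$
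Consequently, for some $n$ we can write $g^n=\sum f_e$ with $N(f_e)>nm(\lambda-\epsilon)$ for all $e$. One of the terms satisfies $v(f_e)\le v(g^n)=nmv(G)$. Take $G'=\dv(f_e)/nm$.
\end{proof}

We need two estimates for tests.
\begin{enumerate}
\item[(T1)] Each adjoint class has a neighbourhood on which $\beta(D)\ge c\|\beta\|$, for a constant $c>0$ independent of $N$ and of the test.
\item[(T2)] If $N\ge\theta\mult_Z$ and $y\notin Z$, then $\|\beta\|\ge\theta/\|H\|$.
\end{enumerate}
Indeed, a multiple of an ample divisor has a section not vanishing at $y$, so $\beta\ge0$ on $\cA$ by \eqref{test}. If the ball of radius $c$ around $D-\kappa$ lies in $\cA$, then $\beta(D)\ge\beta(D-\kappa)\ge c\|\beta\|$. For (T2), apply \eqref{test} to a section of $\mathcal I_Z(H)$ not vanishing at $y$.

From now on, the notation $G_j\to D$ means that the $G_j$ are effective $\Q$-divisors with $G_j\sim_\Q D_j$, for rational $D_j\in V$ converging to $D$.

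\begin{cor}\label{separate}
Let $Z,Z_1,Z_2$ be strata and let $G_j\to D$, with $D$ adjoint and $\mult_ZG_j\to0$. Suppose that $\liminf\mult_WG_j>0$ for every component $W$ of the (possibly empty) intersection $Z_1\cap Z_2$. Then there are $G'_j\to D$ with $\mult_ZG'_j\to0$ and
$$\liminf\,(\mult_{Z_1}G'_j+\mult_{Z_2}G'_j)>0.$$
\end{cor}

\begin{proof}
Take a test for $N=\mult_{Z_1}+\mult_{Z_2}$. If $\|\beta\|\ge1/(2\|H\|)$, then $\beta(D_j)\ge c/(2\|H\|)$ for large $j$ by (T1). Otherwise (T2) shows that $y$ lies on a component $W$ of $Z_1\cap Z_2$. For $i\in I(W)$, applying \eqref{test} to $s_i$ gives $\xi(E_i)\ge1-\|\beta\|\ge\frac12$. Hence $\xi(G_j)\ge\frac12\mult_WG_j$. So for large $j$, the number $\xi(G_j)+\beta(D_j)$ has a positive lower bound independent of $j$ and of the test. Apply theorem \ref{division} with $v=\mult_Z$ and $\epsilon=1/j$.
\end{proof}

For $\alpha\in\R^{I(Z)}$ write $\alpha\cdot E=\sum\alpha_iE_i$.

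\begin{cor}\label{divide}
Each adjoint class has a neighbourhood $U$ and a constant $\delta>0$ with the following property. Let $Z\ne Y$ be a stratum, and $w\le w'$ two weights in $\Z_{>0}^{I(Z)}$. Let $G_j\to D\in U$, and suppose that $v_w(G_j)\to e<\delta$ and $v_{w'}(G_j)\to e'<\infty$. Then there are $\alpha\in\R_{\ge0}^{I(Z)}$ and a sequence $G''_j\to D-\alpha\cdot E$ such that $b=\lim v_w(G''_j)$ exists and
$$w\cdot\alpha+\tfrac12b\ge e,\qquad w'\cdot\alpha+b\le e'.$$
\end{cor}

\begin{proof}
Take an open $U$ and $c$ from (T1), and set $\delta=c/(2\|H\|)$. Let
$$N=\tfrac12v_w+\tfrac12\sum_{i\in I(Z)}w_i\ord_{E_i}.$$
We claim that for large $j$ every test satisfies $\xi(G_j)+\beta(D_j)\ge v_w(G_j)$. If $\|\beta\|\ge1/(2\|H\|)$, this follows from $\beta(D_j)\ge\delta$. Otherwise $y\in Z$ by (T2), and $\xi(E_i)\ge w_i-\|\beta\|$ because $N(s_i)=w_i$. The ideal $\fa_n$ is generated by monomials $z^\alpha$ with $w\cdot\alpha\ge n$ and $|\alpha|\le n$, so $\xi\ge n(1-\|\beta\|)$ on $\fa_n$. Therefore
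$$\xi(G_j)+\beta(D_j)\ge v_w(G_j)(1-\|\beta\|)+c\|\beta\|\ge v_w(G_j),$$
as claimed.

Theorem \ref{division} now gives $G'_j\to D$ with $N(G'_j)\ge v_w(G_j)-1/j$ and $v_{w'}(G'_j)\le v_{w'}(G_j)$. Write $G'_j=G''_j+\alpha_j\cdot E$, where $G''_j$ contains no $E_i$ with $i\in I(Z)$. Then
$$N(G'_j)=w\cdot\alpha_j+\tfrac12v_w(G''_j),\qquad v_{w'}(G'_j)\ge w'\cdot\alpha_j+v_w(G''_j).$$
In particular $\alpha_j$ and $v_w(G_j'')$ are bounded. Pass to a convergent subsequence.
\end{proof}

\section{Walls and collapses of the dual complex}

To each stratum $Z$ we attach the set
$$\cP_Z=\{D\in V:\ \text{there are }G_j\to D\text{ with }\mult_ZG_j\to0\}.$$
Thus $\cP_Y$ consists of the pseudoeffective classes, and $D\in\cP_Z$ says that $Z$ is not contained in the non-nef locus of $D$. The set $\cP_Z$ is a closed convex cone. It contains $\cA$, every $E_i$ with $Z\not\subseteq E_i$, and the kernel of $V\to\Pic(Y)\otimes\R$. If $Z'\subseteq Z$ then $\mult_Z\le\mult_{Z'}$, so $\cP_{Z'}\subseteq\cP_Z$. Hence the strata $Z\ne Y$ with $D\in\cP_Z$ form a subcomplex
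$$\Sigma(D)\subseteq\cD(\Delta),$$
which is the whole complex when $D$ is ample.

A \emph{wall} is a pair $(D_0,\gamma)$, where $D_0$ is adjoint, $0\ne\gamma\in V^*$ and $\gamma(D_0)=0$. We say that $Z$ \emph{lies on the wall} if $D_0\in\cP_Z$ and $\gamma\ge0$ on $\cP_Z$. In this case $\gamma>0$ on $\cA$. We fix a wall for the next three statements.

\begin{lemma}\label{gap}
If $Z\ne Y$ lies on the wall and $G\sim_\Q D\in V$ is an effective $\Q$-divisor, then
$$\gamma(D)\ge\mult_Z(G)\cdot\min_{i\in I(Z)}\gamma(E_i).$$
\end{lemma}

\begin{proof}
Choose $G^\circ_j\to D_0$ with $\mult_ZG^\circ_j\to0$. For small rational $\theta>0$, apply corollary \ref{divide} to $G^\circ_j+\theta G\to D_0+\theta D$, with $w=w'=(1,\dots,1)$. Here $e=e'=\theta\mult_ZG$, which forces $b=0$ and $|\alpha|=e$. So $D_0+\theta D-\alpha\cdot E\in\cP_Z$. Apply $\gamma$.
\end{proof}

\begin{lemma}\label{lift}
Let $Z$ be a stratum, $E_0$ a component of $\Delta$ not containing $Z$, and $Z'$ a component of $Z\cap E_0$. Suppose that $Z'$ lies on the wall and $\gamma(E_0)\ge0$. If $G_j\to D$ and $\mult_ZG_j\to0$, then
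$$\gamma(D)\ge\gamma(E_0)\cdot\limsup\mult_{Z'}G_j.$$
\end{lemma}

(If $\gamma(E_0)=0$, the right side is understood to be zero.)

\begin{proof}
If $Z=Y$ then $Z'=E_0$. In this case $D_j-(\ord_{E_0}G_j)E_0\in\cP_{E_0}$, and the lemma follows on applying $\gamma$. So assume that $Z\ne Y$, and put $I=I(Z)$. For an integer $M\ge1$, let $v_M$ be the monomial valuation at $Z'$ with weight $M$ on $E_i$ for $i\in I$, and weight $1$ on $E_0$. We claim that
\begin{equation}\label{bound}
v_M(G_j)\le M\mult_ZG_j+C
\end{equation}
with $C$ independent of $j$ and $M$. Write $mG_j=\dv(g)$ and $n=\mult_Zg$. The image of $g$ in
$$H^0\big(Z,\mathcal I_Z^n/\mathcal I_Z^{n+1}(mD_j)\big)=\bigoplus_{|\alpha|=n}H^0\big(Z,\OO_Z(mD_j-\alpha\cdot E)\big)$$
has a nonzero component $h$, with index $\alpha$ say. Expanding $g$ in the $z_i$ at the generic point of $Z'$ shows that $v_M(g)\le Mn+\ord_{Z'}h$. As $Z$ is projective over a field,
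$$\ord_{Z'}h\le(mD_j-\alpha\cdot E)\cdot H^{\dim Z-1}\cdot Z.$$
Since $D_j$ and $n/m$ are bounded, this is at most $Cm$, which proves \eqref{bound}.

Pass to a subsequence along which $\mult_{Z'}G_j$ tends to its upper limit, and $\psi(M)=\lim_jv_M(G_j)$ exists for every $M$. The function $\psi$ is nondecreasing and bounded by $C$. Let $\psi_\infty$ be its limit. Then $\psi_\infty\ge\psi(1)=\lim\mult_{Z'}G_j$.

Choose $G^\circ_j\to D_0$ with $\mult_{Z'}G^\circ_j\to0$. Then $v_M(G^\circ_j)\to0$ for each $M$. Fix a rational $\theta>0$ with $D_0+\theta D\in U$ and $\theta\psi_\infty<\delta$, where $U$ and $\delta$ are given by corollary \ref{divide} for $D_0$. Apply that corollary to $G^\circ_j+\theta G_j$ and the valuations $v_M$ and $v_{2M}$. We obtain $\alpha=(\alpha_I,\alpha_0)$ and $b$, depending on $M$, with
$$M|\alpha_I|+\alpha_0+\tfrac12b\ge\theta\psi(M),\qquad2M|\alpha_I|+\alpha_0+b\le\theta\psi(2M).$$
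Subtracting, $M|\alpha_I|+\frac12b\le\theta(\psi(2M)-\psi(M))$, which tends to $0$ as $M\to\infty$. Therefore $\alpha_I\to0$, $b\to0$ and $\alpha_0\to\theta\psi_\infty$. Since $\mult_{Z'}\le v_M$, a diagonal sequence shows that
$$D_0+\theta D-\theta\psi_\infty E_0\in\cP_{Z'}.$$
Applying $\gamma$ gives $\gamma(D)\ge\psi_\infty\gamma(E_0)\ge\psi(1)\gamma(E_0)$.
\end{proof}

\begin{prop}\label{pairing}
Let $E_0$ be a component of $\Delta$ with $\gamma(E_0)>0$, and $Z$ a stratum not contained in $E_0$.
\begin{enumerate}
\item If a component of $Z\cap E_0$ lies on the wall, then so does $Z$.
\item If $Z$ lies on the wall, then exactly one component of $Z\cap E_0$ does.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $Z'$ is such a component, then $D_0\in\cP_{Z'}\subseteq\cP_Z$, and $\gamma\ge0$ on $\cP_Z$ by lemma \ref{lift}.

(2) A component $W$ of $Z\cap E_0$ lies on the wall if and only if $D_0\in\cP_W$. Choose $G_j\to D_0$ with $\mult_ZG_j\to0$.

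Suppose that there is no such component. Then $\liminf\mult_WG_j>0$ for every component $W$. Corollary \ref{separate}, with $Z_1=Z$ and $Z_2=E_0$, gives $G'_j\to D_0$ with $\mult_ZG'_j\to0$ and $\ord_{E_0}G'_j\ge\eta$, for some rational $\eta>0$ and all large $j$. The divisors $G'_j-\eta E_0$ show that $D_0-\eta E_0\in\cP_Z$. This is impossible, since $\gamma(D_0-\eta E_0)<0$.

Suppose that there are two such components $Z_1,Z_2$. They are disjoint, so corollary \ref{separate} gives $G'_j\to D_0$ with $\mult_ZG'_j\to0$ and, after relabelling, $\limsup\mult_{Z_1}G'_j>0$. Lemma \ref{lift} then gives $\gamma(D_0)>0$, which is again impossible.
\end{proof}

\begin{thm}\label{collapse}
The following holds for all $A\in\cA$ outside a set of measure zero. Let $t_0\ge0$, and assume for every $t>t_0$ that
\begin{enumerate}
\item $\kappa+tA$ is in the interior of $\cP_Y$, and
\item if a stratum lies on a wall $(\kappa+tA,\gamma)$, then $\gamma(E_i)>0$ for some $i\le s$.
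\end{enumerate}
Then $\cD(\Delta)$ collapses onto $\Sigma(\kappa+t_0A)$.
\end{thm}

\begin{proof}
A closed convex set with nonempty interior in $V$ has a unique supporting hyperplane at each boundary point, outside a set of $(\dim V-1)$-dimensional measure zero \cite[thm 25.5]{rock}. The union of the rays from $\kappa$ through such a set has measure zero. So for almost all $A$, each $\cP_Z$ has a unique supporting hyperplane wherever its boundary meets $\{\kappa+tA:t>0\}$.

Put $D_t=\kappa+tA$. This is ample for large $t$. Since $A$ is interior to $\cP_Z$, the ray meets $\partial\cP_Z$ at most once, and lies in the interior afterwards. As the cones are closed, $\Sigma(D_t)=\Sigma(D_{t+\epsilon})$ for every $t$ and all small $\epsilon>0$. It therefore suffices to show, for $t>t_0$, that $\Sigma(D_t)$ collapses onto $\Sigma(D_{t-\epsilon})$. The latter is obtained by deleting the set $\cK$ of strata with $D_t\in\partial\cP_Z$.

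Each $Z\in\cK$ lies on a unique wall $(D_t,\gamma)$ with $\gamma(A)=1$. This partitions $\cK$ into subsets $\cK_\gamma$. If $Z\in\cK_\gamma$, then any stratum $W\subseteq Z$ in $\Sigma(D_t)$ is also in $\cK_\gamma$. So the sets $\cK_\gamma$ can be removed independently.

Fix $\gamma$, and choose a component $E_0$ of $\Delta$ with $\gamma(E_0)>0$. By (1), $Y$ does not lie on the wall. So proposition \ref{pairing} divides $\cK_\gamma$ into pairs $(Z,Z')$, with $Z\not\subseteq E_0$ and $Z'$ a component of $Z\cap E_0$. Remove these pairs in order of decreasing $|I(Z)|$. When the turn of $(Z,Z')$ comes, consider a stratum $W\subsetneq Z$ of $\Sigma(D_t)$. If $W$ is a component of $Z\cap E_0$, then $W=Z'$. Otherwise $I(W)$ contains a further index besides those of $Z$ and $E_0$, so $W$ belongs to a pair which has already been removed. Thus the cell of $Z$ is a proper face only of the cell of $Z'$, and removing the pair is an elementary collapse.
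\end{proof}

\section{Dual complexes of singularities}

Let $x$ be a closed point of a normal variety of dimension at least two over a perfect field, and let $X$ be the spectrum of its local ring. Let $\Theta$ be a $\Q$-divisor on $X$ with coefficients in $[0,1]$, such that $K_X+\Theta$ is $\Q$-Cartier. Let $\phi:Y\to X$ be a projective log resolution, with exceptional divisor $\Gamma=\sum E_i$, and let $B$ be the strict transform of $\Theta$. We assume that
\begin{enumerate}
\item[(R1)] some ample divisor on $Y$ is supported on $\Gamma$, and
\item[(R2)] $\fa\OO_Y$ is invertible for some $\fm_x$-primary ideal $\fa$.
\end{enumerate}
These hold if $\phi$ is the blow-up of an $\fm_x$-primary ideal, or a composition of blow-ups over a subset of codimension at least two which begins with the blow-up of $x$. Condition (R1) is automatic if $X$ is $\Q$-factorial.

We are in case (a), with $\Delta=\phi^{-1}(x)_{red}=E_1+\dots+E_s$. The log discrepancies $a_i$ are defined by
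$$\kappa=K_Y+\Gamma+B\sim_\Q\phi^*(K_X+\Theta)+\sum a_iE_i.$$
They are all positive when $(X,\Theta)$ is klt.

\begin{thm}\label{sing}
\begin{enumerate}
\item[]
\item If $(X,\Theta)$ is klt, then $\cD(\Delta)$ is collapsible.
\item If $(X,\Theta)$ is log canonical, klt away from $x$, and $a_i=0$ for some $i$, then $\cD(\Delta)$ collapses onto the subcomplex of cells all of whose vertices have $a_i=0$.
\end{enumerate}
\end{thm}

Let $V$ be the span of $\kappa$ and the $E_i$. It contains an ample divisor by (R1). As $X$ is local, $\kappa\sim_\Q\sum a_iE_i$. Making this substitution, we attach to each $D\in V$ an equivalent divisor $\sum d_iE_i$.

\begin{lemma}\label{izumi}
Suppose that $i\le s$ and $D\in\cP_{E_i}$. Then $d_i\le0$. If $d_l<0$ for some $l\le s$, then $d_i<0$.
\end{lemma}

\begin{proof}
Take $G_j\to D$ with $\ord_{E_i}G_j\to0$. We can write
$$G_j=\sum_ld_{l,j}E_l+\frac1{n_j}\dv(h_j),$$
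where $d_{l,j}\to d_l$. The rational function $h_j$ has no poles off $\Gamma$, so it is regular on the normal scheme $X$. This gives $d_i\le0$. By the theorem of Izumi and Rees \cite{rees}, any two divisorial valuations centred at the maximal ideal of an excellent normal local domain bound each other up to constant factors. So there is $\eta>0$ with
$$\ord_{E_i}h_j\ge\eta\ord_{E_l}h_j\ge-\eta\,n_jd_{l,j}.$$
In the limit, $d_i\le\eta d_l$.
\end{proof}

\begin{proof}[Proof of theorem \ref{sing}]
Write $\fa\OO_Y=\OO(-\Phi)$. Then $-\Phi$ is globally generated, and $\Phi\ge\Delta$ has support $\Delta$. Since $\phi$ is birational and $X$ is affine, every divisor on $Y$ is linearly equivalent to an effective one. So $\cP_Y=V$, which gives the first hypothesis of theorem \ref{collapse}. Fix an effective $G\sim-H$, and $C_1>0$ with $\mult_ZG\le C_1$ for all strata $Z$. Fix $C_2>0$ with $\kappa+C_2H$ ample. Let
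$$t_1=\max(C_1C_2,\ 2a_1,\dots,2a_s).$$

Take $A=-\Phi+A'$, with $A'\in\cA$ small and general, so that theorem \ref{collapse} applies to $A$. The divisor attached to $A$ is $-\sum c_iE_i$, and the one attached to $\kappa+tA$ has coefficients $d_i(t)=a_i-tc_i$. Since $a_i>0$ for $i>s$, we can take $A'$ so small that
$$c_i\ge\tfrac12\ \text{ for }i\le s,\qquad d_i(t)>0\ \text{ for }i>s\text{ and }0\le t\le t_1.$$
Put $t_0=\min_{i\le s}a_i/c_i$, so that $0\le t_0\le t_1$.

We check the second hypothesis of theorem \ref{collapse}. Suppose that $t>t_0$, that $Z$ lies on a wall $(\kappa+tA,\gamma)$, and that $\gamma(E_i)\le0$ for all $i\le s$. Lemma \ref{gap} applied to $G$ gives
\begin{equation}\label{gapeq}
0<\gamma(H)\le C_1\max_{i\le s}(-\gamma(E_i))\le C_1\gamma(-\Phi).
\end{equation}

{\bf Case 1.} $t>t_1$. Then
$$\gamma(\kappa+tA)\ge\gamma(\kappa)+t\gamma(-\Phi)\ge(t/C_1-C_2)\gamma(H)>0.$$

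{\bf Case 2.} $t_0<t\le t_1$. We have $\gamma(\kappa+tA)=\sum d_i(t)\gamma(E_i)$. For $i>s$ the divisor $E_i$ does not contain $Z$, so $\gamma(E_i)\ge0$ and the corresponding term is nonnegative. Suppose that $i\le s$ and $\gamma(E_i)<0$. Then $Z\subseteq E_i$, so $\kappa+tA\in\cP_{E_i}$. As $t>t_0$, some $d_l(t)$ with $l\le s$ is negative. Hence $d_i(t)<0$ by lemma \ref{izumi}, and the $i$th term is positive. There is at least one such $i$ by \eqref{gapeq}. So again $\gamma(\kappa+tA)>0$.

Both cases contradict the definition of a wall. Therefore $\cD(\Delta)$ collapses onto $\Sigma(\kappa+t_0A)$. The divisor $\sum d_i(t_0)E_i$ is effective, so this subcomplex contains every stratum $Z$ with $d_i(t_0)=0$ for all $i\in I(Z)$. By lemma \ref{izumi} it contains no others. In (2) we have $t_0=0$, and we are done. In (1) the $a_i$ are positive, so for general $A'$ the minimum defining $t_0$ is attained only once. The subcomplex is then a vertex.
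\end{proof}

For an isolated singularity over a perfect field, all SNC resolutions which are isomorphisms away from the singular point have homotopy equivalent dual complexes \cite{th}. Thus we obtain:

\begin{cor}
Suppose that an isolated klt singularity $(X,x)$ over a perfect field has a log resolution which is the blow-up of an $\fm_x$-primary ideal. Then the dual complex of every log resolution which is an isomorphism away from $x$ is contractible.
\end{cor}

\section{Degenerations and the essential skeleton}

Now let $R$ be a discrete valuation ring with perfect residue field. Let $Y$ be regular, flat and projective over $R$. We assume that the generic fibre $X$ is smooth and geometrically connected of dimension $n\ge1$, and that the closed fibre $\sum m_iE_i$ has SNC support $\Delta$. We also assume that either $R$ is the local ring of a smooth curve over a perfect field, or the $m_i$ are invertible in $R$. So we are in case (a) or (b), with $\Gamma=\Delta$, $B=0$ and $\kappa=K+\Delta$. Every projective semistable model is allowed, in equal or mixed characteristic.

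\begin{prop}\label{degen}
For almost all $A\in\cA$, and all $t_0\ge0$ with $\kappa+t_0A\in\cP_Y$, the complex $\cD(\Delta)$ collapses onto $\Sigma(\kappa+t_0A)$.
\end{prop}

\begin{proof}
For $t>t_0$, the class $\kappa+tA$ is interior to $\cP_Y$. Suppose that $Z$ lies on a wall $(\kappa+tA,\gamma)$. Then $Z\neq Y$. The closed fibre is principal, so $\sum m_i\gamma(E_i)=0$. If no $\gamma(E_i)$ were positive, they would all vanish. Lemma \ref{gap} would then give $\gamma\ge0$ on $\cP_Y$, which is impossible as $\gamma$ is nonzero and vanishes at an interior point. So theorem \ref{collapse} applies.
\end{proof}

The identification of the final complex uses a standard consequence of Zariski's lemma.

\begin{lemma}\label{zariski}
Let $P=\sum p_iE_i$, with real coefficients and $\min p_i=0$. Then $\Sigma(P)$ consists of the strata $Z$ with $p_i=0$ for all $i\in I(Z)$.
\end{lemma}

\begin{proof}
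These strata belong to $\Sigma(P)$, since $P$ is effective. Conversely, suppose that $G_j\to P$ and $\ord_{E_e}G_j\to0$. We must show that $p_e=0$. For a divisor $D$, let $(D,E_l)$ be the degree of $D\cdot H^{n-1}$ on $E_l$. The matrix $((E_i,E_l))$ is symmetric and annihilates $(m_i)$, and its off-diagonal entries are positive exactly for components which meet, and zero otherwise. As $\Delta$ is connected, its kernel is spanned by $(m_i)$.

Write $G_j=G_j^h+\sum g_{i,j}E_i$ with $G_j^h$ horizontal. The numbers $(G_j^h,E_l)$ are nonnegative, and
$$\sum_lm_l(G_j^h,E_l)=\sum_lm_l(G_j,E_l)\to\sum_lm_l(P,E_l)=0.$$
So each of them tends to zero, and $\sum_i(p_i-g_{i,j})(E_i,E_l)\to0$ for every $l$. Hence there are real $\lambda_j$ with $p_i-g_{i,j}-\lambda_jm_i\to0$ for all $i$. An index with $p_i=0$ gives $\limsup\lambda_j\le0$, while the index $e$ gives $\lambda_j\to p_e/m_e$. Thus $p_e=0$.
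\end{proof}

If $K_X$ is torsion, then $\kappa\sim_\Q\sum a_iE_i$, where the $a_i\in\Q$ are unique up to adding a multiple of $(m_i)$. The \emph{essential subcomplex} of $\cD(\Delta)$ consists of the cells all of whose vertices minimize $a_i/m_i$.

\begin{thm}\label{cy}
\begin{enumerate}
\item[]
\item If $K_X$ is pseudoeffective, then $\cD(\Delta)$ collapses onto $\Sigma(K+\Delta)$, the subcomplex of strata not contained in the non-nef locus of $K+\Delta$.
\item If $K_X$ is torsion, then $\cD(\Delta)$ collapses onto the essential subcomplex.
\end{enumerate}
\end{thm}

\begin{proof}
A section of a line bundle on $X$ extends to $Y$ after multiplication by a power of the uniformizer. So $\kappa\in\cP_Y$ when $K_X$ is pseudoeffective, and (1) is proposition \ref{degen} with $t_0=0$. In (2), normalize the $a_i$ so that $\min a_i/m_i=0$, and apply lemma \ref{zariski}.
\end{proof}

\begin{cor}
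Let $X$ be a smooth projective geometrically connected variety with torsion canonical class, over a complete discretely valued field with perfect residue field. Suppose that $X$ has a regular projective model with reduced SNC closed fibre. Then the essential skeleton $\Sk(X)$ is a strong deformation retract of $X^{an}$. In particular it is connected.
\end{cor}

\begin{proof}
For such a model, $\cD(\Delta)$ embeds in $X^{an}$ as a strong deformation retract \cite[thm 5.2]{berk99}. Under this embedding, $\Sk(X)$ is the essential subcomplex \cite[thm 4.7.5]{mn}. Now apply theorem \ref{cy}.
\end{proof}

Finally, we extend part of \cite[thm 4]{dfkx}, which concerns rationally connected fibres over $\mathbb C$, to families of Fano varieties in characteristic $p$.

\begin{thm}
Suppose that $R$ is the local ring of a smooth curve over a perfect field, and that some ample divisor $A_0$ on $Y$ restricts to a positive multiple of $-K_X$ in $\Pic(X)\otimes\Q$. Then $\cD(\Delta)$ is collapsible.
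\end{thm}

The hypothesis on $A_0$ holds for every $Y$ when $X$ is Fano and $\Pic(X)$ has rank one.

\begin{proof}
Let $V$ be the span of $\kappa$, $A_0$ and the $E_i$. Every element of $V$ restricts to a multiple of $K_X$. So for $A\in\cA$ there is a unique $t_0>0$ such that $\kappa+t_0A$ restricts to zero. This class is $\R$-linearly equivalent to a divisor $P=\sum p_iE_i$, which we normalize by $\min p_i/m_i=0$. Replacing $A$ by $A+\sum\epsilon_iE_i$ leaves $t_0$ unchanged, and adds $t_0\epsilon_i$ to $p_i$ before normalization. Hence, for almost all $A$, exactly one $p_i$ vanishes. By proposition \ref{degen} and lemma \ref{zariski}, $\cD(\Delta)$ collapses onto the corresponding vertex.
\end{proof}

\end{document}
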